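\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\swapnumbers
\numberwithin{equation}{section}

\newtheorem{lsu}[equation]{The Lacey--Sawyer--Uriarte-Tuero Theorem}
\newtheorem{mtheo}[equation]{Main Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\C{\mathbb C}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\H{\mathcal H}
\def\S{\mathcal S}
\def\F{\mathcal F}
\def\N{\mathcal N}
\def\diam{\operatorname{diam}}
\def\Re{\operatorname{Re}}

\title[Hausdorff Measures and Integrable Distortion]
{The Sharp Distortion of Hausdorff Measures under Maps of Integrable Distortion in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

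\begin{abstract}
Let $h$ and $g$ be gauge functions, and let $f$ range over the normalized homeomorphisms of the disk whose distortion is dominated in the mean by a given nonincreasing integrable function $k$. Then, with absolute constants,
\[
\sup_{f,\ \H^h(E)\le N}\H^g(fE)\ \simeq\ \limsup_{r\to0}\ n\,g\Bigl(\sqrt{\Phi(nr^2)/n}\Bigr),
\qquad n=\frac N{h(r)},
\]
where $\Phi$ is given by an explicit integral of $k$. This yields a necessary and sufficient condition for $\H^h(E)=0$ to imply $\H^g(fE)=0$. For constant $k$ and power gauges one recovers the theorem of Lacey, Sawyer and Uriarte-Tuero that was conjectured by Astala.
\end{abstract}

\maketitle

\section{Introduction}

An orientation-preserving homeomorphism $f\in W^{1,1}_{\rm loc}$ between planar domains has \emph{finite distortion} if
\[
|Df(z)|^2\le K(z)J_f(z)\qquad\text{a.e.}
\]
for some measurable $K$ with values in $[1,\infty)$. Here $|Df|$ is the operator norm and $J_f$ is the Jacobian. The least such function is denoted $K_f$, and $f$ is \emph{$K$-quasiconformal} when $K_f$ is bounded by the constant $K$. Astala \cite{A} found the optimal bounds for the distortion of area and of Hausdorff dimension by quasiconformal maps, and asked whether they persist for Hausdorff measures. After the case $t'=1$ had been settled in \cite{ACMOU}, the answer was given in \cite{LSU}.

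\begin{lsu}\label{t.lsu}
If $f$ is $K$-quasiconformal, $E$ is compact and $0<t<2$, then
\[
\H^t(E)=0\quad\Longrightarrow\quad\H^{t'}(fE)=0,\qquad t'=\frac{2Kt}{2+(K-1)t}.
\]
\end{lsu}

Astala, Clop, Tolsa, Uriarte-Tuero and Verdera \cite{ACTUV} strengthened this to the inequality $\H^{t'}(fE)\le C\,\H^t(E)^{t'/(Kt)}$ for normalized $f$, a result due to Tolsa. They also treated a class of gauges which are regular perturbations of $r^t$.

We ask what becomes of Theorem~\ref{t.lsu} when $K_f$ is merely integrable and both gauges are arbitrary. Let $k:(0,\infty)\to[1,\infty)$ be nonincreasing and integrable near $0$. Denote by $\F(k)$ the class of homeomorphisms $f$ of finite distortion of the unit disk $\D$ onto itself such that $f(0)=0$ and
\begin{equation}\label{e.class}
\int_UK_f\,dA\le\int_0^{|U|}k(a)\,da\qquad\text{for all measurable }U\subset\D.
\end{equation}
If $K_f$ is integrable, then \eqref{e.class} holds with $k$ the decreasing rearrangement of $K_f$, extended by $1$. So, by the Riemann mapping theorem, every planar homeomorphism with $K_f\in L^1_{\rm loc}$ belongs locally to some $\F(k)$, up to conformal changes of variable. Put
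\begin{equation}\label{e.Phi}
\bar k(a)=\frac1a\int_0^ak(b)\,db,\qquad
\Phi(a)=\exp\Bigl(-\int_a^1\frac{db}{b\,\bar k(b)}\Bigr),\qquad 0<a\le1,
\end{equation}
and $\Phi(a)=1$ for $a\ge1$. Then $\Phi(a)$ is nondecreasing and $\Phi(a)/a$ is nonincreasing.

A \emph{gauge} is a continuous nondecreasing function $h$ on $[0,\infty)$, vanishing exactly at $0$, for which $h(r)/r^2$ is nonincreasing. The last condition is the customary normalization in the plane, as $h(r)$ and $r^2\inf_{\rho\le r}h(\rho)/\rho^2$ define comparable Hausdorff measures. For gauges $h,g$ and $N>0$ define
\begin{equation}\label{e.Gamma}
\Gamma(N)=\limsup_{r\to0}\ n\,g(s),\qquad\text{where}\quad
n=\frac N{h(r)},\quad s=\sqrt{\frac{\Phi(nr^2)}n}.
\end{equation}
One should think of $n$ disks of radius $r$ being sent to $n$ disks of radius $s$. Note that $s\to0$ as $r\to0$. Since $n\,g(s)=\Phi(nr^2)\,g(s)/s^2$, the function $\Gamma$ is nondecreasing, and we set $\Gamma(0)=\lim_{N\to0}\Gamma(N)$.

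\begin{mtheo}\label{t.main}
There is an absolute constant $C$ such that for every $k$ as above, all gauges $h,g$, and all $0\le N<\infty$,
\begin{equation}\label{e.main}
C^{-1}\Gamma(N)\le\sup\bigl\{\H^g(fE): f\in\F(k),\ E\subset\D,\ \H^h(E)\le N\bigr\}\le C\,\Gamma(N).
\end{equation}
The lower bound already holds with the supremum restricted to compact $E$.
\end{mtheo}

No further regularity is required of $k$, $h$ or $g$, and $\Gamma$ may be infinite. The case $N=0$ identifies every valid statement of the form of Theorem~\ref{t.lsu}.

\begin{corollary}\label{c.null}
The implication
\[
\H^h(E)=0\quad\Longrightarrow\quad\H^g(fE)=0
\]
holds for all $f\in\F(k)$ and $E\subset\D$ if and only if $\Gamma(0)=0$. For $g(s)=s^d$ with $0<d<2$, it holds if and only if $h_d(r)=O(h(r))$ as $r\to0$, where $h_d(r)$ is the unique solution $m>0$ of
\[
m^{2-d}=\Phi(r^2/m)^d.
\]
\end{corollary}

Let us compare some particular cases with earlier work. If $k\equiv K$, then $\Phi(a)=a^{1/K}$ for $a\le 1$, and the gauges $r^t$, $s^{t'}$ give $\Gamma(N)=N^{t'/(Kt)}$. This is Theorem~\ref{t.lsu} together with the inequality from \cite{ACTUV}. If $h(r)=g(r)=r^2$, then $\Gamma=\Phi$, so that $|fE|\le C\,\Phi(|E|)$ is the sharp area distortion inequality in $\F(k)$. In particular, all maps of $\F(k)$ preserve sets of area zero exactly when $\Phi(0+)=0$. For Orlicz conditions on $K_f$, criteria of this kind go back to \cite{KKMOZ}.

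If $\exp(pK_f)$ is integrable, the setting of David \cite{D} and of \cite{AGRS}, one can take $k(a)=\frac1p\log\frac1a+O(1)$. Then $\Phi(a)\simeq\log^{-p}(1/a)$ near $0$, and we obtain
\begin{equation}\label{e.david}
\begin{aligned}
\H^h(E)=0\ &\Longrightarrow\ \H^d(fE)=0, & h(r)&=\log^{-pd/(2-d)}(1/r),\\
\dim E<2\ &\Longrightarrow\ \H^g(fE)<\infty,\qquad & g(s)&=s^2\log^p(1/s).
\end{aligned}
\end{equation}
The first problem was studied by Clop and Herron \cite{CH}, and was solved at the level of dimension, for $p>1$, by Hitruhin \cite{Hi}. For the second, Koskela, Zapadinskaya and Z\"urcher \cite{KZZ} reached every power of the logarithm below $p$. If only $\exp(pK_f/\log(e+K_f))$ is integrable, a case considered in \cite{RZZ}, then $\Phi(a)\simeq(\log\log(1/a))^{-p}$, and \eqref{e.david} holds with $\log\log$ in place of $\log$.

Here is an outline of the proof. The argument of \cite{LSU} splits $f$ into finitely many maps of small dilatation and loses a constant at each of them, which cannot be afforded when $K_f$ is unbounded. We return instead to the method of Gehring and Reich \cite{GR}, and differentiate along a path joining $f$ to a rotation. Frostman's lemma reduces the upper bound to Lemma~\ref{l.pairs}, on finitely many weighted pairs of points. The quantity to be differentiated is an entropy, as in \cite{A,EH}, but it is formed from maximal densities. These take over the role of the packing condition of \cite{LSU} and of its local $A_1$ form in \cite{ACTUV}.

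There are two main points. The first is an $L\log L$ inequality for the Beurling transform with leading constant one, Proposition~\ref{p.beurling}. It is proved in Section~\ref{s.beurling} and converted into a bound for velocities in Section~\ref{s.field}. The second is the choice of path. We truncate a Beltrami coefficient, a familiar device (see \cite[Chapter 20]{AIM}), in such an order that the largest distortion acts first. The errors are then damped by the rest of the motion, and their sum is bounded independently of $k$. This is carried out in Section~\ref{s.flow}. The examples, in Section~\ref{s.examples}, adapt the Cantor sets of Astala \cite{A} and Uriarte-Tuero \cite{U}.

Throughout, $C$ and $c$ are positive absolute constants whose values may vary.

\section{Principal Propositions}

A \emph{configuration} is a finite family of two-point sets $P_i\subset\C$ with weights $m_i>0$ such that $\sum_im_i=1$. For a set $I$ of indices write $m(I)=\sum_{i\in I}m_i$ and $P_I=\bigcup_{i\in I}P_i$. The \emph{densities} of the configuration are
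\begin{equation}\label{e.density}
\lambda_i=\max_{I\ni i}\ \frac{m(I)}{(\diam P_I)^2}.
\end{equation}
We write $\lambda_i(f)$ for the densities of the configuration $(fP_i,m_i)$. The two halves of the Main Theorem rest on the next two statements.

\begin{lemma}\label{l.pairs}
For every $f\in\F(k)$ and every configuration in $\D$,
\[
\sum_im_i\log\Bigl[\lambda_i(f)\,\Phi\Bigl(\frac{(\diam P_i)^2}{m_i}\Bigr)\Bigr]\ge-C.
\]
\end{lemma}

\begin{proposition}\label{p.examples}
If $0\le N<\infty$ and $0<\gamma<\Gamma(N)$, there are $f\in\F(k)$ and a compact set $E\subset\D$ with $\H^h(E)\le N$ and $\H^g(fE)\ge c\gamma$.
\end{proposition}

Let $\H^g_\delta(X)$ be the infimum of $\sum g(\diam X_i)$ over countable covers of $X$ by sets of diameter at most $\delta$, so that $\H^g=\lim_{\delta\to0}\H^g_\delta$. We use Frostman's lemma in the following form \cite[Section II]{Ca}. For a bounded open set $O$ and a gauge $g$, one has $\H^g_\infty(O)\le C\sup\omega(O)$, where $\omega$ runs over the measures with compact support in $O$ such that $\omega(X)\le g(\diam X)$ for all Borel sets $X$. The constant is absolute because $g(2s)\le4g(s)$.

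\begin{proof}[Proof of Theorem~\ref{t.main}]
The lower bound is Proposition~\ref{p.examples}. For the upper bound we may assume $N>0$ and $\Gamma(N)<\infty$. Let $\H^h(E)\le N$, and fix $\gamma>\Gamma(N)$ and $\delta>0$.

Cover $E$ by open sets $U_i\subset\D$ of diameters $r_i>0$ with $\sum h(r_i)\le2N$. Let $n_i,s_i$ correspond to $r_i$ as in \eqref{e.Gamma}. If the cover is fine enough, then
\begin{equation}\label{e.cover}
\sum_i1/n_i\le2,\qquad s_i\le\delta,\qquad n_i\,g(s_i)\le\gamma.
\end{equation}
Define a gauge $g_\delta$ by $g_\delta(s)=g(s)$ for $s\le\delta$ and $g_\delta(s)=s^2g(\delta)/\delta^2$ for $s\ge\delta$. Covering large sets by squares of diameter $\delta$ shows that $\H^g_\delta\le C\H^{g_\delta}_\infty$. Let $\omega$ be a measure of mass $M$, compactly supported in $\bigcup fU_i$, with $\omega(X)\le g_\delta(\diam X)$. By Frostman's lemma it is enough to show that $M\le C\gamma$. We may suppose $M>4\gamma$.

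Partition the support of $\omega$ into finitely many Borel sets $X_i\subset fU_i$, and retain only the indices with $\omega(X_i)\ge M/(4n_i)$. By \eqref{e.cover}, the retained sets have total mass $M'\ge M/2$. Put $m_i=\omega(X_i)/M'$, so that $m_i\ge1/(4n_i)$. Choose pairs $P_i\subset f^{-1}X_i$ with $\diam fP_i\ge\frac12\diam X_i>0$.

Let $I\ni i$, and let $\rho$ be the diameter of $\bigcup_{j\in I}X_j$. Then $\rho\le5\diam fP_I$. Also $g_\delta(\rho)\ge\omega(X_i)>\gamma/n_i\ge g_\delta(s_i)$, so $\rho>s_i$. Hence
\[
M'm(I)\le g_\delta(\rho)\le\rho^2\,\frac{g(s_i)}{s_i^2}\le\frac{\rho^2\gamma}{\Phi(n_ir_i^2)}.
\]
It follows that $\lambda_i(f)\,\Phi(n_ir_i^2)\le50\gamma/M$. On the other hand,
\[
\Phi\bigl((\diam P_i)^2/m_i\bigr)\le\Phi(4n_ir_i^2)\le4\,\Phi(n_ir_i^2).
\]
Lemma~\ref{l.pairs} now gives $\log(200\gamma/M)\ge-C$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.null}]
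The first assertion is \eqref{e.main} with $N=0$. For $g(s)=s^d$ we have $n\,g(s)=n^{1-d/2}\Phi(nr^2)^{d/2}$. Multiplying $n$ by $q$ multiplies this expression by a factor between $q$ and $q^{1-d/2}$, and it equals $1$ exactly at $n=1/h_d(r)$. Therefore $\Gamma(N)$ lies between $q$ and $q^{1-d/2}$, where $q=N\limsup_{r\to0}h_d(r)/h(r)$.
\end{proof}

Two further Propositions go into Lemma~\ref{l.pairs}. The Cauchy and Beurling transforms of a bounded, compactly supported function $\mu$ are
\[
\mathcal C\mu(z)=-\frac1\pi\int\frac{\mu(\zeta)}{\zeta-z}\,dA(\zeta),\qquad
\S\mu(z)=-\frac1\pi\,{\rm p.v.}\!\int\frac{\mu(\zeta)}{(\zeta-z)^2}\,dA(\zeta).
\]
They satisfy $(\mathcal C\mu)_{\bar z}=\mu$ and $(\mathcal C\mu)_z=\S\mu$. The operator $\S$ is an isometry of $L^2$, is bounded on $L^3$, and maps $L^\infty$ to BMO; see \cite[Chapter 4]{AIM}. Let $\mathcal M$ be the centered Hardy--Littlewood maximal operator over disks.

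\begin{proposition}\label{p.beurling}
Let $w\ge0$ be bounded and compactly supported, with $\int w\,dA=1$. If $a>0$ and $|G|\le a$, then
\[
\int_G|\S w|\,dA\le1+\int w\,\log_+(36\,a\,\mathcal Mw)\,dA.
\]
\end{proposition}

When $w$ is a multiple of a characteristic function, this is, apart from the lower order term, the infinitesimal form of the area distortion theorem \cite{GR,A,EH}.

\begin{proposition}\label{p.field}
Given a configuration, choose for each $i$ a set $I_i$ attaining the maximum in \eqref{e.density}, and points $p_i,q_i\in P_{I_i}$ with $|p_i-q_i|=\diam P_{I_i}$. Let $|\mu|\le\chi_G$, where $G$ is bounded and $|G|\le a$, and put
\[
\delta_i=\Re\frac{\mathcal C\mu(p_i)-\mathcal C\mu(q_i)}{p_i-q_i}.
\]
Then
\begin{align}
\sum_im_i\,\delta_i&\le\sum_im_i\log_+(a\lambda_i)+C,\label{e.A}\\
\sum_im_i\,\lambda_i^{-1/3}|\delta_i|&\le C\,a^{1/3}.\label{e.B}
\end{align}
\end{proposition}

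\section{An $L\log L$ inequality for the Beurling transform}\label{s.beurling}

We prove Proposition~\ref{p.beurling}. The Calder\'on--Zygmund decomposition would lose the constant one, so we replace it by partial balayage. We need the following standard facts about the obstacle problem; see Gustafsson and Sakai \cite{GS}. For $\tau>0$, among the continuous functions $u\ge0$ on $\C$ with $\Delta u\le\tau-w$ in the sense of distributions there is a least one, $u_\tau$. It has compact support, belongs to $W^{2,p}$ for all $p<\infty$, and satisfies $\Delta u_\tau=\tau-w$ on $\Omega_\tau=\{u_\tau>0\}$. By minimality, $\Omega_\tau$ shrinks as $\tau$ grows.

\begin{lemma}\label{l.barrier}
If $x\in\Omega_\tau$, then $\tau<36\,\mathcal Mw(x)$.
\end{lemma}

\begin{proof}
Let $q_r(\zeta)=\frac1{4\pi}\bigl(\log(r^2/|\zeta|^2)-1+|\zeta|^2/r^2\bigr)$ for $|\zeta|<r$, and $q_r=0$ elsewhere. Then $q_r\ge0$ and $\Delta q_r=(\pi r^2)^{-1}\chi_{B(0,r)}-\delta_0$. The function
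\[
u(\zeta)=\int q_{|z-x|/2}(\zeta-z)\,w(z)\,dA(z)
\]
is continuous and nonnegative, and $u(x)=0$. If $|\zeta-z|<\frac12|z-x|$, then $\frac23|\zeta-x|<|z-x|<2|\zeta-x|$. Hence
\[
(\Delta u+w)(\zeta)\le\frac9{\pi|\zeta-x|^2}\int_{B(x,2|\zeta-x|)}w\,dA\le36\,\mathcal Mw(x).
\]
If $\tau\ge36\,\mathcal Mw(x)$, minimality gives $u_\tau(x)\le u(x)=0$.
\end{proof}

Off $\Omega_\tau$ the gradient of $u_\tau$ vanishes, and so its second derivatives vanish a.e.\ there. Consequently $w\le\tau$ a.e.\ off $\Omega_\tau$, and the function
\[
w_\tau=w+\Delta u_\tau=\tau\chi_{\Omega_\tau}+w\chi_{\C\setminus\Omega_\tau}
\]
satisfies $\S w_\tau=\S w+4(u_\tau)_{zz}=\S w$ a.e.\ off $\Omega_\tau$. Since $\int\Delta u_\tau=0$ and $\S$ is an isometry,
\begin{equation}\label{e.bal}
\tau|\Omega_\tau|=\int_{\Omega_\tau}w,\qquad
\int_{\C\setminus\Omega_\tau}|\S w|^2\le\tau^2|\Omega_\tau|+\int_{\C\setminus\Omega_\tau}w^2.
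\end{equation}
Let $\Lambda(x)$ be the supremum of $1/a$ and of all $\tau$ with $x\in\Omega_\tau$. Then $w\le\Lambda$ a.e. By Fubini's theorem and the identity in \eqref{e.bal},
\[
T:=\int_{1/a}^\infty|\Omega_\tau|\,d\tau=\int(\Lambda-1/a)\,dA=\int w\log(a\Lambda)\,dA.
\]
Integrating the inequality in \eqref{e.bal} against $\tau^{-2}d\tau$ over $(1/a,\infty)$ gives
\[
\int\frac{|\S w|^2}\Lambda\,dA\le T+\int\frac{w^2}\Lambda\,dA\le T+1.
\]
Also $\int_G\Lambda\,dA\le T+1$. By the Cauchy--Schwarz inequality, $\int_G|\S w|\,dA\le T+1$. Finally $\log(a\Lambda)\le\log_+(36\,a\,\mathcal Mw)$ by Lemma~\ref{l.barrier}, and Proposition~\ref{p.beurling} follows.

\section{The Proof of Proposition~\ref{p.field}}\label{s.field}

Pick $z_i\in P_i$, let $r_i=|p_i-q_i|$, and let $B_i$ be the closed disk with center $z_i$ and radius $r_i$. It contains $P_i$, $p_i$ and $q_i$. Averages over $B_i$ are written $\langle\,\cdot\,\rangle_i$. Set
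\[
\N(z,\rho)=\{i: r_i\le\rho,\ |z_i-z|\le2\rho\},\qquad\N_j=\N(z_j,r_j).
\]
The pairs indexed by $\N(z,\rho)$ lie within $3\rho$ of $z$. So \eqref{e.density} gives the packing condition
\begin{equation}\label{e.pack}
m(\N(z,\rho))\le36\,\rho^2\lambda_i\qquad\text{for every }i\in\N(z,\rho).
\end{equation}

We begin with \eqref{e.B}. Let $V=\mathcal C\mu$. Morrey's inequality gives $|\delta_i|^3\le C\langle|DV|^3\rangle_i$. Fix $t>0$ and consider the indices with $|\delta_i|^3>t\lambda_i$. Selecting their disks greedily in order of decreasing radius, we find disjoint disks $B_j$ among them such that each of these indices lies in one of the corresponding sets $\N_j$. By \eqref{e.pack}, their total weight is at most
\[
36\sum_jr_j^2\lambda_j\le\frac Ct\sum_j\int_{B_j}|DV|^3\,dA\le\frac{Ca}t.
\]
It is also at most $1$, and integration in $t$ yields \eqref{e.B}.

For \eqref{e.A}, apply Morrey's inequality to $V(z)-\langle\S\mu\rangle_i\,z$. As $\|\S\mu\|_{\rm BMO}\le C$, the John--Nirenberg inequality gives $\delta_i\le\Re\langle\S\mu\rangle_i+C$. Put $w=\sum_im_i\chi_{B_i}/|B_i|$. The kernel of $\S$ is symmetric, so $\int w\,\S\mu=\int\mu\,\S w$. By Proposition~\ref{p.beurling},
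\begin{equation}\label{e.dual}
\sum_im_i\delta_i\le\int_G|\S w|\,dA+C\le\sum_im_i\bigl\langle\log_+(a\,\mathcal Mw)\bigr\rangle_i+C.
\end{equation}

Let $\Theta_i$ be the supremum of the averages of $w$ over the disks $B(z_i,\rho)$ with $\rho\ge r_i$. On $B_i$ we have $\mathcal Mw\le\mathcal M(w\chi_{2B_i})+4\Theta_i$. The weak type inequality for $\mathcal M$ therefore gives $\langle\log_+(\mathcal Mw/\Theta_i)\rangle_i\le C$, and so
\begin{equation}\label{e.theta}
\bigl\langle\log_+(a\,\mathcal Mw)\bigr\rangle_i\le\log_+(a\lambda_i)+\Theta_i/\lambda_i+C.
\end{equation}
Suppose that $B_j$ meets $B(z_i,\rho)$, where $\rho\ge r_i$. If $r_j\le\rho$, then $j$ belongs to $\N(z_i,\rho)$, a set which contains $i$. Otherwise $i\in\N_j$. Thus, by \eqref{e.pack},
\[
\pi\Theta_i\le36\lambda_i+\sum_{j\,:\,i\in\N_j}\frac{m_j}{r_j^2}.
\]
Using \eqref{e.pack} once more,
\[
\pi\sum_im_i\frac{\Theta_i}{\lambda_i}\le36+\sum_j\frac{m_j}{r_j^2}\sum_{i\in\N_j}\frac{m_i}{\lambda_i}\le72.
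\]
Together with \eqref{e.dual} and \eqref{e.theta}, this proves \eqref{e.A}.

\section{The Proof of Lemma~\ref{l.pairs}}\label{s.flow}

We first need a form of the `conformal outside' area estimate of \cite{A,EH} that does not require bounded distortion. It is stated for the inverse map.

\begin{lemma}\label{l.stable}
Consider orientation-preserving homeomorphisms $F\in W^{1,2}(\D)$ of $\D$ onto itself with $F(0)=0$.
\begin{itemize}
\item[(a)] Any sequence of such maps with $\|F_{\bar z}\|_2\to0$ has a subsequence converging to a rotation, locally uniformly and with traces converging in $L^2(\T)$.
\item[(b)] If $F_{\bar z}=0$ a.e.\ outside $G\subset\D$, then $|G|\le C\int_G|DF|^2\,dA$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\varepsilon=\|F_{\bar z}\|_2$, and let $\sum c_ne^{in\theta}$ be the trace of $F$ on the unit circle $\T$. It has modulus one, because $|F(z)|\to1$ as $|z|\to1$. Write
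\[
F=\sum_{n\ge0}c_nz^n+\sum_{n<0}c_n\bar z^{|n|}+R,\qquad R\in W_0^{1,2}(\D).
\]
Integration by parts gives $\|R_z\|_2=\|R_{\bar z}\|_2$ and
\[
\varepsilon^2=\pi\sum_{n<0}|n||c_n|^2+\|R_{\bar z}\|_2^2,\qquad
\sum_nn|c_n|^2=\frac1\pi\int_\D J_F\,dA\le1=\sum_n|c_n|^2.
\]
Hence $\sum_{n\ge2}(n-1)|c_n|^2\le|c_0|^2+2\varepsilon^2/\pi$, and therefore
\begin{equation}\label{e.stable}
\|F_z-c_1\|_2^2+(1-|c_1|^2)\le C(|c_0|^2+\varepsilon^2).
\end{equation}
So far the condition $F(0)=0$ has not been used.

In (a), the maps are bounded in $W^{1,2}$. Being homeomorphisms, they are locally equicontinuous by the Courant--Lebesgue lemma. A subsequence converges weakly, locally uniformly, and in $L^2(\T)$. The limit is holomorphic and vanishes at $0$. So $c_0\to0$, and \eqref{e.stable} shows that the limit is a rotation.

In (b) we have $\varepsilon^2\le\int_G|DF|^2$, so we may assume that $\varepsilon$ is below any fixed absolute constant. By (a), the trace of $F$ is then close to a rotation. It follows that for $|b|\le\frac12$ the mean over $\T$ of $F_b=(F-b)/(1-\bar bF)$ is within $\frac12$ of $-b$. By Brouwer's theorem this mean vanishes for some such $b$. Apply \eqref{e.stable} to $F_b$, noting that the M\"obius map involved has derivative at most $3$ on $\D$. We get $\|(F_b)_z-c_1'\|_2\le C\varepsilon$ for a constant $c_1'$ with $|c_1'|\ge\frac12$. Thus
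\[
\tfrac14|G|\le2\int_G|(F_b)_z|^2\,dA+C\varepsilon^2\le C\int_G|DF|^2\,dA.\qedhere
\]
\end{proof}

Now fix $f\in\F(k)$ and a configuration in $\D$. Hencl and Koskela \cite{HK} proved that the inverse of a planar homeomorphism with integrable distortion lies in $W^{1,2}_{\rm loc}$ and has finite distortion. Let $\psi=f^{-1}$. Both $f$ and $\psi$ are differentiable a.e., by the Gehring--Lehto theorem, and $K_\psi=K_f\circ\psi$ a.e.\ on $\{J_\psi>0\}$. The area formula gives, for $\kappa\ge0$,
\begin{equation}\label{e.change}
\int_{\{K_\psi>\kappa\}}K_\psi J_\psi\,dA\le\int_{\{K_f>\kappa\}}K_f\,dA.
\end{equation}
In particular $\psi\in W^{1,2}(\D)$.

\subsection*{The path}
Let $\mu_\psi$ be the Beltrami coefficient of $\psi$, taken to be $0$ where $D\psi=0$. For $\kappa\ge1$, let $\psi_\kappa$ be the quasiconformal self-map of $\D$, fixing $0$ and $1$, whose coefficient has the same argument as $\mu_\psi$ and modulus $\min(|\mu_\psi|,\frac{\kappa-1}{\kappa+1})$. Define
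\[
f_\kappa=\psi_\kappa\circ f,\qquad F_\kappa=f_\kappa^{-1}=\psi\circ\psi_\kappa^{-1},\qquad G_\kappa=\psi_\kappa(\{K_\psi>\kappa\}).
\]
Then $f_1=f$. Quasiconformal changes of variable preserve finiteness of the Dirichlet integral, so $F_\kappa\in W^{1,2}(\D)$. By the composition formula for Beltrami coefficients, $(F_\kappa)_{\bar z}=0$ a.e.\ off $G_\kappa$, while $K_{F_\kappa}\circ\psi_\kappa=K_\psi/\kappa$ on $\{K_\psi>\kappa\}$. Hence \eqref{e.change} gives
\begin{equation}\label{e.energy}
\int_{G_\kappa}|DF_\kappa|^2\,dA\le\frac1\kappa\int_{\{K_f>\kappa\}}K_f\,dA.
\end{equation}
The right side tends to $0$ as $\kappa\to\infty$. By Lemma~\ref{l.stable}(a), the maps $F_\kappa$, and hence their inverses $f_\kappa$, converge locally uniformly to a rotation along some sequence $\kappa\to\infty$.

Let $a_\kappa=\sup\{a\in(0,1]:\bar k(a)>\kappa\}$, with $\sup\emptyset=0$. We claim that
\begin{equation}\label{e.active}
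|G_\kappa|\le C\,a_\kappa.
\end{equation}
This is trivial if $a_\kappa=1$. If $a_\kappa<1$, then
\begin{equation}\label{e.akappa}
\int_0^{a_\kappa}k=\kappa\,a_\kappa.
\end{equation}
Moreover $|\{K_f>\kappa\}|\le a_\kappa$, since a subset of slightly larger area would violate \eqref{e.class}. So the right side of \eqref{e.energy} is at most $a_\kappa$, and Lemma~\ref{l.stable}(b) gives \eqref{e.active}.

\subsection*{The velocities}
For $\kappa'>\kappa$, extend $\psi_{\kappa'}\circ\psi_\kappa^{-1}$ to $\C$ by reflection. It fixes $0,1,\infty$, and its coefficient $\nu$ satisfies
\[
|\nu|\le\frac{\kappa'-\kappa}{2\kappa}\,\chi_{G_\kappa\cup G_\kappa^*},
\]
where $G_\kappa^*$ is the reflection of $G_\kappa$ in $\T$. By the variational formula for normalized solutions of the Beltrami equation \cite[Chapter V]{Ah}, this map equals
\begin{equation}\label{e.var}
z-\frac1\pi\int_\C\nu(\zeta)\Bigl(\frac1{\zeta-z}-\frac z{\zeta-1}+\frac{z-1}\zeta\Bigr)dA(\zeta)+O(\|\nu\|_\infty^2),
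\end{equation}
uniformly for $z\in\D$ and small $\|\nu\|_\infty$. Thus each trajectory $\kappa\mapsto f_\kappa(p)$ is locally Lipschitz.

Fix a value of $\kappa$ at which the trajectories of all points $p$ of the configuration are differentiable. The kernel in \eqref{e.var} is integrable, so we may pass to a weak$^*$ limit of $-2\kappa\nu/(\kappa'-\kappa)$ as $\kappa'\downarrow\kappa$. Let $\mu$ be the restriction of this limit to $2\D$. For all these points $p$ we obtain
\[
-2\kappa\,\partial_\kappa f_\kappa(p)=(\mathcal C\mu+H)(f_\kappa(p)),
\]
with $H$ holomorphic in $\D$. Here $|\mu|\le1$, and $\mu$ vanishes off a set of area at most $17|G_\kappa|$. For $|\zeta|>2$ the $z$-derivative of the kernel is $O(|\zeta|^{-3})$. Reflecting $G_\kappa^*$ back into $\D$, we find
\[
\sup_\D|H'|\le C\int_{G_\kappa}\Bigl(\frac1{|\zeta|}+\frac1{|\zeta-1|}\Bigr)dA(\zeta)\le C|G_\kappa|^{1/2}.
\]

Write $\lambda_i=\lambda_i(f_\kappa)$ and $x_i(\kappa)=\log(4\lambda_i)$. Taking all indices in \eqref{e.density} shows that $x_i\ge0$. Each $x_i$ is formed by maxima and minima from finitely many locally Lipschitz functions
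\[
\log\bigl(4m(I)\bigr)-2\log|f_\kappa(p)-f_\kappa(q)|.
\]
For a.e.\ $\kappa$, its derivative equals that of any of these functions which agrees with it at $\kappa$. Hence $|\kappa x_i'-\delta_i|\le Ca_\kappa^{1/2}$, where $\delta_i$ is as in Proposition~\ref{p.field} for the configuration $(f_\kappa P_i,m_i)$. That Proposition and \eqref{e.active} give, for a.e.\ $\kappa$,
\begin{align}
\kappa\sum_im_i\,x_i'&\le\sum_im_i\log_+(a_\kappa e^{x_i})+C,\label{e.A2}\\
\kappa\sum_im_i\,\lambda_i^{-1/3}|x_i'|&\le C\,a_\kappa^{1/3}.\label{e.B2}
\end{align}

\subsection*{The entropy}
Define
\[
\phi(\kappa,x)=\int_0^x\frac{dy}{\min(\kappa,\bar k(e^{-y}))},\qquad
\mathcal E(\kappa)=\sum_im_i\,\phi(\kappa,x_i(\kappa)).
\]
The function $\mathcal E$ is locally Lipschitz. The derivative $\partial_x\phi$ is continuous, and the right derivative of $\phi$ in $\kappa$ is
\[
-\kappa^{-2}\bigl|\{y\in(0,x):\bar k(e^{-y})>\kappa\}\bigr|=-\kappa^{-2}\log_+(a_\kappa e^x).
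\]
Writing $k_i=\bar k(e^{-x_i})$, we have for a.e.\ $\kappa$
\[
\mathcal E'(\kappa)=\frac1{\kappa^2}\sum_im_i\bigl(\kappa x_i'-\log_+(a_\kappa e^{x_i})\bigr)
+\sum_im_i\Bigl(\frac1{k_i}-\frac1\kappa\Bigr)_+x_i'.
\]
By \eqref{e.A2}, the first term is at most $C\kappa^{-2}$. This is where the leading constant in Proposition~\ref{p.beurling} matters.

The second term vanishes when $a_\kappa=0$, by \eqref{e.B2}. Suppose that $a_\kappa>0$ and $k_i<\kappa$. Then $a_\kappa<e^{-x_i}\le1$, so \eqref{e.akappa} gives $\kappa a_\kappa\le e^{-x_i}k_i\le k_i/\lambda_i$. As $k_i\ge1$, we get
\[
k_i^{-1}\le k_i^{-1/3}\le(\kappa\,a_\kappa\lambda_i)^{-1/3}.
\]
By \eqref{e.B2}, the second term is at most $C\kappa^{-4/3}$. Both bounds are integrable on $(1,\infty)$, and $\phi(1,x)=x$. Therefore
\[
\mathcal E(\kappa)\le\mathcal E(1)+C=\sum_im_i\log\bigl(4\lambda_i(f)\bigr)+C,\qquad\kappa\ge1.
\]

Let $\kappa\to\infty$ along a sequence for which $f_\kappa$ tends to a rotation. Then $\lambda_i(f_\kappa)\to\lambda_i({\rm id})$, and $\phi(\kappa,x)\to-\log\Phi(e^{-x})$ locally uniformly in $x$. We conclude that
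\[
-\sum_im_i\log\Phi\Bigl(\frac1{4\lambda_i({\rm id})}\Bigr)\le\sum_im_i\log\lambda_i(f)+C.
\]
Since $\lambda_i({\rm id})\ge m_i/(\diam P_i)^2$ and $\Phi$ is nondecreasing, Lemma~\ref{l.pairs} is proved.

\section{The Proof of Proposition~\ref{p.examples}}\label{s.examples}

The examples are assembled from radial stretchings. When $k$ has large jumps, the stretching with distortion $k$ does not realize $\Phi$, so we first redistribute $k$.

\begin{lemma}\label{l.tilde}
There is a nonincreasing $\tilde k\ge1$ with $\int_0^a\tilde k\le\int_0^ak$ for all $a>0$, such that
\[
\Psi(a)=\exp\Bigl(-\int_a^1\frac{db}{b\,\tilde k(b)}\Bigr)\ge e^{-4}\,\Phi(a),\qquad0<a\le1.
\]
\end{lemma}

\begin{proof}
Let $A(a)=\int_0^ak$ and $\tilde A(a)=\inf_{q\ge1}q^{-1/2}A(qa)$. Then $\tilde A$ is concave on $(0,\infty)$, and $a\le\tilde A(a)\le A(a)$. So its right derivative $\tilde k$ is nonincreasing and at least $1$, and $\int_0^a\tilde k=\tilde A(a)$. The function
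\[
\tilde A(a)/\sqrt a=\inf_{b\ge a}A(b)/\sqrt b
\]
is nondecreasing, and it is locally constant on $\{\tilde A<A\}$.

Put $v(a)=a/\tilde A(a)\in(0,1]$. By the above, $\frac12\le v\tilde k\le1$ everywhere and $v\tilde k=\frac12$ on $\{\tilde A<A\}$. Since $av'=v(1-v\tilde k)$ a.e., we have a.e.
\[
\frac1{\tilde k}-v=\frac{1-v\tilde k}{\tilde k}\le2av',\qquad
v-\frac1{\bar k}\le v\,\chi_{\{\tilde A<A\}}\le2av'.
\]
Adding these, and integrating against $da/a$, gives $\log(\Phi/\Psi)\le4$.
\end{proof}

\subsection*{The construction}
Let $N_j=N$ if $N>0$, and $N_j=1/j$ if $N=0$. Then $\Gamma(N_j)>\gamma$. Call $r>0$ \emph{$j$-admissible} if the numbers
\begin{equation}\label{e.ma}
m=h(r)/N_j,\qquad a=\min(1,r^2/m)
\end{equation}
satisfy $m\le1/j$ and $g\bigl(\sqrt{m\Phi(a)}\bigr)>\gamma m$. By \eqref{e.Gamma}, there are arbitrarily small $j$-admissible $r$.

We construct finite generations of disjoint closed disks $D$, with parameters $m_D,a_D$, and bi-Lipschitz self-maps $f_j$ of $\D$. A disk $D$ of generation $j$ has radius $\sqrt{m_Da_D}$, and $f_j$ maps it by a dilation and a translation onto a disk of radius
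\[
s_D=\sqrt{m_D\Psi(a_D)}.
\]
Generation $0$ is the disk with center $\frac12$ and parameters $m=\frac1{16}$, $a=1$, and $f_0$ is the identity.

Let $D'$ be of generation $j-1$. By Vitali's covering theorem, we can cover all but a fraction $4^{-j}$ of its area by finitely many disjoint closed disks $\widehat D$ in its interior, each of radius $\sqrt{m\,a_{D'}}$, where $m$ comes from some $j$-admissible $r$. We use only values of $r$ smaller than all those of earlier generations. The corresponding number $a$ in \eqref{e.ma} then satisfies $a\le a_{D'}$. The disk $D$ concentric with $\widehat D$, with parameters $m_D=m$ and $a_D=a$, is a \emph{child} of $D'$. Summing over the children,
\begin{equation}\label{e.children}
(1-4^{-j})\,m_{D'}\le\sum m_D\le m_{D'}.
\end{equation}

Let $f_j=f_{j-1}$ off the disks $\widehat D$. If $\widehat D$ has center $z_0$, put
\[
f_j\bigl(z_0+\sqrt{m_Db}\;e^{i\theta}\bigr)=f_{j-1}(z_0)+\sqrt{m_D\Psi(b)}\;e^{i\theta},\qquad a_D\le b\le a_{D'},
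\]
and extend $f_j$ to $D$ as a similarity. We call $b$ the \emph{label} of such a point of $\widehat D\setminus D$. The distortion of $f_j$ there is $\tilde k(b)$, almost everywhere.

Let $E$ be the compact set of points that lie in a disk of every generation. The radii of $D$ and of $f_jD$ are at most $j^{-1/2}$ in generation $j\ge1$. So the $f_j$ converge uniformly to a homeomorphism $f$ of $\D$ with $f(0)=0$.

\subsection*{The distortion}
Let $K=\tilde k(b)$ at the points with label $b$, and $K=1$ elsewhere. For $0<a\le1$, the points with label less than $a$ are covered by the disks of radius $\sqrt{m_Da}$ concentric with those $D$ for which $a_D<a\le a_{D'}$. None of these $D$ descends from another, so $\sum m_D\le\frac1{16}$ by \eqref{e.children}. Hence $|\{K>\tilde k(a)\}|\le a$, which is also clear for $a>1$. It follows that $\int_UK\le\int_0^{|U|}\tilde k\le\int_0^{|U|}k$ for every measurable $U$.

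Since $|Df_j|\le(KJ_{f_j})^{1/2}$ and $\int J_{f_j}=\pi$, the differentials $Df_j$ are uniformly integrable. Off $E$ they are eventually independent of $j$. On $E$ they form a nondecreasing sequence of multiples of the identity. So they converge in $L^1$. Thus $f\in W^{1,1}$ with $K_f\le K$, and $f\in\F(k)$.

\subsection*{The measures}
A disk $D$ of generation $j$ has radius at most the corresponding $r$, so $h(\diam D)\le4N_jm_D$. By \eqref{e.children}, $\H^h(E)\le N$. Admissibility and Lemma~\ref{l.tilde} give, in every generation $j\ge1$,
\begin{equation}\label{e.good}
\gamma\,m_D\le e^4g(s_D).
\end{equation}
Define a measure $\omega$ of mass $\frac1{16}$ on $fE$ by dividing the mass of each $fD'$ among the images of its children, in proportion to the $m_D$. By \eqref{e.children}, $\omega(fD)\le\frac32m_D$. In particular $\omega$ has no atoms.

Let $X$ be a set whose diameter $\rho>0$ is less than all the $s_D$ of generations $0$ and $1$. Then $X\cap fE$ is covered by the disks $fD$ which meet $X$ and satisfy $s_D\le\rho<s_{D'}$, where $D'$ is the parent of $D$. The corresponding disks $f\widehat D$ are disjoint, and their radii $\hat s_D$ satisfy $m_D/\hat s_D^2=m_{D'}/s_{D'}^2$. Applying \eqref{e.good} to both $D$ and $D'$, we get
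\[
\gamma\,m_D\le e^4g(\rho)\min\bigl(1,\hat s_D^2/\rho^2\bigr).
\]
Each $f\widehat D$ contains a disk of radius $\min(\rho,\hat s_D)$ that meets $X$. These smaller disks are disjoint and lie in one disk of radius $3\rho$, so $\sum\min(1,\hat s_D^2/\rho^2)\le9$. Hence $\gamma\,\omega(X)\le Cg(\diam X)$, and therefore $\H^g(fE)\ge c\gamma$. This proves Proposition~\ref{p.examples}, and with it the Main Theorem.

\begin{remark}
Taking $g$ in place of $g_\delta$ in the proof of Theorem~\ref{t.main}, and allowing covers by sets of any size, gives an estimate for contents. If $f\in\F(k)$ and $\H^h_\infty(E)\le N$ with $N>0$, then, in the notation of \eqref{e.Gamma},
\[
\H^g_\infty(fE)\le C\sup_{r>0}\ n\,g(s).
\]
Applied to $f^{-1}$, our results give lower bounds for $fE$ in terms of $K_{f^{-1}}$. For unbounded $k$ the class $\F(k)$ need not be closed under inversion, and lower bounds in terms of $K_f$ are a separate question that we do not address.
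\end{remark}

\end{document}
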